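\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{positivity}{(Thm.~\ref{positivity_theorem}) Positivity theorem}
\newtheorem*{slinequality}{(Cor.~\ref{sl_corollary}) Stable $w$-length inequality}
\newtheorem*{dichotomy}{(Thm.~\ref{dichotomy_theorem}) Dichotomy theorem}
\newtheorem*{universal}{(Cor.~\ref{universal_corollary})}
\newtheorem*{simplering}{(Thm.~\ref{simple_theorem})}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\l{\textnormal{l}}
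\def\sl{\textnormal{sl}}
\def\scl{\textnormal{scl}}
\def\SL{\textnormal{SL}}
\def\GL{\textnormal{GL}}
\def\E{\textnormal{E}}
\def\PE{\textnormal{PE}}
\def\gr{\textnormal{gr}}
\def\gap{\textnormal{gap}}
\def\diag{\textnormal{diag}}

\begin{document}

\title{Stable W-length in noncommutative universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 3$ the group $\E_n(\Z\langle x,y\rangle)$ generated by elementary matrices over a free
ring has property (T) and maps onto $\SL(nm,\Z)$ for every $m$. Stable $W$-length vanishes in these
quotients. We prove that in the group itself, stable $w$-length is nontrivial for every nontrivial word $w$ in a
commutator subgroup, with a lower bound independent of $n$. The group has an infinite dimensional space of
quasimorphisms, is not boundedly generated by elementary matrices, and is in fact
{\em acylindrically hyperbolic}. More generally, if $R$ is a nonnegatively graded domain whose degree
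zero part is central, then $\E_n(R)$ modulo its center is acylindrically hyperbolic if and only if
$R$ satisfies neither Ore condition. We also find a simple ring $R$ for which none of the
groups $\E_n(R)$, $n \ge 3$, is simple modulo its center.
\end{abstract}

\maketitle

\section{Introduction}

Conjugation-invariant norms tend to be large on groups with some negative curvature, and small on groups
of higher rank; see \cite{BIP} for many instances. Calegari and Zhuang \cite{CZ} introduced a family of
invariants that measure this contrast. For a word $w$, the {\em stable $w$-length} of an element $g$
is the linear growth rate of the number of values of $w^{\pm1}$ needed to express $g^k$. The word $[x,y]$ gives stable
commutator length, or $\scl$. They observed that stable $w$-length is nontrivial in free and hyperbolic groups for
all nontrivial $w$ in a commutator subgroup, and that it vanishes for all $w$ in $\SL(n,\Z)$ when
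$n\ge 3$. One of their stated aims was to find out how far such vanishing extends.

For $\SL(n,\Z)$ the vanishing comes from bounded generation by elementary matrices \cite{Carter_Keller}.
It is one of several signs that this group has no negative curvature. Higher rank lattices have no unbounded
quasimorphisms \cite{Burger_Monod}, and lattices in higher rank simple groups have only elementary actions on hyperbolic
spaces \cite{Haettel}.

\medskip

A good deal of the rigidity of $\SL(n,\Z)$ does not depend on the ring $\Z$. For a ring $R$, let
$\E_n(R)$ be the group generated by the elementary $n\times n$ matrices, and let $n\ge 3$. When $R$ is a polynomial ring over
$\Z$ these groups are called {\em universal lattices} \cite{Shalom}. When $R$ is a free associative
ring they are called {\em noncommutative universal lattices}, and were used by Kassabov \cite{Kassabov} in the construction of expanders.
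Ershov and Jaikin-Zapirain \cite{EJ} proved that $\E_n(R)$ has property (T) for {\em every} finitely
generated ring $R$, using only the commutation relations among elementary matrices. It is natural to
ask whether the vanishing of stable $w$-length, and the absence of negative curvature, are equally
insensitive to the ring.

What was known points towards rigidity. Mimura proved that $\scl$ vanishes on $\SL(n,R)$
for Euclidean $R$ and $n\ge 6$ \cite{Mimura_Euclid}. He also extended the Burger--Monod theorem to commutative
universal lattices with $n\ge 4$, for unitary coefficients without invariant vectors \cite{Mimura_Banach}.
Over commutative rings, and over many others, the normal subgroups of $\E_n(R)$ are governed by the ideals
of $R$ (see \cite{Hahn_OMeara}). Bounded generation by elementary matrices, and by commutators, does fail for
$\SL(n,\mathbb C[x])$ \cite{vdK, Dennis_Vaserstein}. But the reason is that $\mathbb C$ has infinite
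transcendence degree, and Mimura's theorem shows that for $n\ge 6$ the failure is not seen by $\scl$. Gerasimov
\cite{Gerasimov} built rings for which $\E_n$ is far from normal in $\GL_n$, but the
free product behavior in his examples comes from matrices outside $\E_n$. The group $\E_2$ of a free algebra has long been known to behave like
an amalgam \cite{Cohn}, as one expects in rank one.

\medskip

We show that the noncommutative universal lattices are negatively curved, for every $n$. As far as we know, it
had not been decided for any $n\ge 3$ whether they have an unbounded quasimorphism, or
whether they are boundedly generated by elementary matrices.

The reason is a failure of linear algebra. Over a free ring, two vectors in $R^n$ need not lie in
a common hyperplane, and two hyperplanes need not have a nonzero vector in common. We let $\GL_n(R)$ act on a space
of norms on $R^n$, modeled on the Goldman--Iwahori description of an affine building
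\cite{Goldman_Iwahori}. Any two points are joined by a canonical path, obtained by taking
pointwise maxima. The first failure produces vertices on these paths, which we call {\em gates}, that can only lie on the
parts of a triangle where two sides coincide. The second failure lets a path pass through one gate after another.

Our canonical paths are analogues of Garside normal forms, and the way we use them is
inspired by the work of Calvez and Wiest on braid and Artin groups \cite{CW_graph, CW_Artin}. The quasimorphisms
are counting functions in the manner of Brooks \cite{Brooks} and Epstein--Fujiwara \cite{Epstein_Fujiwara}.

\subsection{Statement of results}

In \S~\ref{basic_section} we fix notation and describe the rings we use. They are the domains $R$
with a degree function and two elements $x,y$ of equal positive degree, whose leading terms have no nonzero common
multiple on either side. We call $x,y$ an {\em independent pair}. Examples are $\Z\langle x,y\rangle$,
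free algebras on at least two letters over any field, and the group rings of nonabelian free groups and of hyperbolic surface groups.

The space of norms is constructed in \S~\ref{geometry_section}. In \S~\ref{quasimorphism_section} we use it to prove

\begin{positivity}
Let $R$ have an independent pair, and let $n\ge 3$. There is a free subgroup $H$ of rank $2$ in $\E_n(R)$
such that for every nontrivial $h\in H$, some homogeneous quasimorphism $\phi$ on $\GL_n(R)$
has $\phi(h)\ge 1$ and defect at most $12$. In particular $\scl(h)\ge 1/24$ in $\E_n(R)$.
The space of homogeneous quasimorphisms on $\E_n(R)$ is infinite dimensional.
\end{positivity}

\begin{slinequality}
With the same hypotheses, for every nontrivial $w$ in the commutator subgroup of a free group there is a $w$-word $g$ in
$\E_n(R)$ with
$$\frac 1 {24\,\scl(w)+12} \le \sl(g|w) \le 1.$$
\end{slinequality}

The remaining words have zero stable length in every group, so the list of words cannot be enlarged. The proofs show that
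$\E_n(R)$ is not boundedly generated by elementary matrices, or even by their conjugates.

In \S~\ref{acylindrical_section} we determine exactly when the group is acylindrically hyperbolic, for a
natural class of graded rings. Write $\PE_n(R)$ for $\E_n(R)$ modulo its center.

\begin{dichotomy}
Let $R=\bigoplus_{d\ge 0}R_d$ be a graded domain in which $R_0$ is central, and let $n\ge 3$. Then
$\PE_n(R)$ is acylindrically hyperbolic if and only if $R$ is neither left nor right Ore.
\end{dichotomy}

\begin{universal}
Let $R$ be a free associative algebra on at least two letters, over $\Z$ or over a finite field, and let $n\ge 3$. Then $\E_n(R)$ is
acylindrically hyperbolic. In particular, every countable group embeds in a quotient of $\E_n(R)$, and $\E_n(R)$ has a
nonabelian free normal subgroup, which contains no nontrivial elementary matrix.
\end{universal}

So the normal subgroups of these groups are not governed by ideals. This can happen even when there are no ideals to speak of.

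\begin{simplering}
There is a simple domain $R$ such that $\PE_n(R)$ is acylindrically hyperbolic, and hence not simple, for every $n\ge 3$.
\end{simplering}

Our method needs a noncommutative ring. It says nothing about quasimorphisms or bounded
generation for $\SL(n,\Z[x])$. It also does not bear on the question in \cite{CZ} of whether stable $w$-length
vanishes in amenable groups.

\section{Basic properties}\label{basic_section}

\subsection{$W$-length and quasimorphisms}

We follow the notation of \cite{CZ}. Let $w$ be an element of a free group $F$. A {\em $w$-word} in a group $G$ is an image of $w$
under a homomorphism $F\to G$. For $g$ in the subgroup generated by the $w$-words, $\l(g|w)$ is the least
number of $w$-words and inverses of $w$-words with product $g$, and $\sl(g|w)=\lim_k \l(g^k|w)/k$. If $w\notin[F,F]$
then $\sl(\cdot|w)$ is zero in every group. If $w\in[F,F]$ is nontrivial, then
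\begin{equation}\label{CZ_inequality}
\scl_G(g)\le \sl_G(g|w)\left(\scl_F(w)+\tfrac 1 2\right).
\end{equation}
Both facts are proved in \cite{CZ}, \S~2.

A function $\phi:G\to\R$ is a {\em quasimorphism} if its {\em defect}
$D(\phi)=\sup_{g,h}|\phi(g)+\phi(h)-\phi(gh)|$ is finite. It is {\em homogeneous} if $\phi(g^k)=k\phi(g)$ for all $k\in\Z$.
We need three standard facts, all in \cite{Calegari_scl}, Chapter~2. The homogenization $\lim_k\phi(g^k)/k$ of a quasimorphism $\phi$ is a homogeneous quasimorphism
of defect at most $2D(\phi)$. A homogeneous quasimorphism is a class function. Finally, for homogeneous $\phi$ and $g\in[G,G]$ one has the
easy half of Bavard duality \cite{Bavard}:
\begin{equation}\label{Bavard_inequality}
|\phi(g)|\le 2D(\phi)\,\scl(g).
\end{equation}

\subsection{Rings with a degree function}

Rings are associative with $1\ne0$. A {\em domain} is a ring without zero divisors, not necessarily commutative. It is
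{\em right Ore} if $aR\cap bR\ne 0$ for all nonzero $a,b$, and {\em left Ore} if $Ra\cap Rb\ne0$ for all nonzero $a,b$.

For $i\ne j$, the {\em elementary matrix} $e_{ij}(r)$ differs from the identity by the entry $r$ in position $(i,j)$.
For $n\ge 3$ the group $\E_n(R)$ is perfect, since $e_{ij}(r)=[e_{ik}(r),e_{kj}(1)]$ for distinct $i,j,k$. Its center consists of those of its
elements that are scalar matrices with entry in the center of $R$.

\begin{definition}
A {\em degree function} on a domain $R$ is a map $\deg:R\setminus\{0\}\to\Z$, extended by $\deg 0=-\infty$, such that
$$\deg(ab)=\deg a+\deg b, \qquad \deg(a-b)\le\max(\deg a,\deg b).$$
\end{definition}

\begin{notation}
We write $A=\bigoplus_d\{\deg\le d\}/\{\deg\le d-1\}$ for the associated graded ring, and $\bar a\in A$ for the leading
term of a nonzero $a\in R$. The ring $A$ is a domain.
\end{notation}

A graded domain has an obvious degree function, for which $A=R$.

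\begin{definition}
An {\em independent pair} in a domain with a degree function is a pair of elements $x,y$ of the same positive degree with
$$\bar xA\cap\bar yA=0 \quad\text{and}\quad A\bar x\cap A\bar y=0.$$
\end{definition}

\begin{lemma}\label{monomial_lemma}
Let $x,y$ be an independent pair, and let the $p_i$ be distinct words of the same length in $x$ and $y$. Let $a_i\in A$. If
$\sum a_i\bar p_i=0$, or if $\sum\bar p_ia_i=0$, then every $a_i$ is zero.
\end{lemma}
\begin{proof}
In the first case, sort the terms by the last letter of $p_i$. The relation becomes $b\bar x+c\bar y=0$, so
$b=c=0$. These are relations of the same kind among shorter words, and we conclude by induction. In the second case sort by the first letter.
\end{proof}

\begin{example}[free rings]
In a free associative algebra over a commutative domain, any two of the free generators form an independent pair.
\end{example}

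\begin{example}[group rings]
Suppose the group $\Gamma$ contains a nonabelian free group and maps onto $\Z$, and that $\Z\Gamma$ is a domain. The map to $\Z$ grades
$\Z\Gamma$. Its kernel contains a free group on two elements $a,b$. The augmentation ideal of $\Z[\langle a,b\rangle]$ is free on $a-1$ and $b-1$ on
either side, and $\Z\Gamma$ is a free module over this subring on either side. So for any $t\in\Gamma$ of positive degree, $(a-1)t(a-1)$ and $(b-1)t(b-1)$ form an independent pair.
\end{example}

\begin{lemma}\label{Ore_lemma}
Let $R=\bigoplus_{d\ge0}R_d$ be a graded domain with $R\ne R_0$ which is neither left nor right Ore. Then $R$ has an independent pair.
\end{lemma}
\begin{proof}
Suppose $aR\cap bR\ne 0$ for all nonzero {\em homogeneous} $a,b$. Then the nonzero homogeneous elements form a right Ore set.
The localization is a graded ring in which every nonzero homogeneous element is invertible, so it is a skew Laurent polynomial ring
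over a division ring. Such a ring is a Noetherian domain, hence right Ore. Clearing denominators shows that $R$ is right Ore, which is false.

So there are nonzero homogeneous $a,b$ with $aR\cap bR=0$. By symmetry there are nonzero homogeneous $c,d$ with $Rc\cap Rd=0$. Choose a nonzero
homogeneous $z$ of positive degree, and put $x=a(bdz)c$ and $y=b(acz)d$.
\end{proof}

\section{Geometry of $\E_n(R)$}\label{geometry_section}

In this section $R$ is a domain with a degree function, and $n\ge 3$. Let $M=R^n$ be the right $R$-module of column
vectors, with standard basis $e_1,\dots,e_n$. The group $\GL_n(R)$ acts on $M$ on the left.

\subsection{Gauges}

\begin{definition}
Given a basis $b_1,\dots,b_n$ of $M$ and integers $d_1,\dots,d_n$, the function
$$\nu\Bigl(\sum b_ia_i\Bigr)=\max_i\,(d_i+\deg a_i)$$
is a {\em basic gauge} on $M$. A {\em gauge} is the pointwise maximum of finitely many basic gauges. A {\em vertex} is
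a gauge up to the addition of an integer constant.
\end{definition}

We use the same letter for a gauge and its vertex when no confusion can result. The group $\GL_n(R)$ acts on gauges and on vertices by
$(g\nu)(m)=\nu(g^{-1}m)$. All the constructions below are equivariant for this action.

Every gauge satisfies $\nu(m-m')\le\max(\nu(m),\nu(m'))$ and $\nu(ma)=\nu(m)+\deg a$. So if $\mu$ is a gauge and $\nu$ is a basic gauge as above, then
$\mu\le\nu+\max_i(\mu(b_i)-d_i)$. Every gauge dominates a basic one, and therefore the difference of any two gauges is a {\em bounded} function on
$M\setminus\{0\}$. Differences of gauges are always taken on this set.

A gauge $\nu$ determines a graded right $A$-module
$$\gr_\nu M=\bigoplus_d\{\nu\le d\}/\{\nu\le d-1\}.$$
Its nonzero homogeneous elements are the leading terms $\bar m$ of the nonzero vectors $m$. Adding a constant to $\nu$ only shifts the grading.
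If $\mu\le\nu$, the identity of $M$ induces a map of graded $A$-modules
$$\pi_{\nu\mu}:\gr_\nu M\to\gr_\mu M$$
which kills $\bar m$ exactly when $\mu(m)<\nu(m)$.

\begin{lemma}\label{embedding_lemma}
For every gauge $\nu$, the module $\gr_\nu M$ embeds in a free $A$-module.
\end{lemma}
\begin{proof}
If $\nu$ is basic, $\gr_\nu M$ is free on $\bar b_1,\dots,\bar b_n$. In general write $\nu=\max_j\nu_j$ with each $\nu_j$ basic. For each nonzero $m$ some $j$ has
$\nu_j(m)=\nu(m)$. So the maps $\pi_{\nu\nu_j}$ together embed $\gr_\nu M$ in $\bigoplus_j\gr_{\nu_j}M$.
\end{proof}

\begin{definition}
Two vertices are {\em neighbors} if they have representatives $\nu,\mu$ for which the set of values of $\nu-\mu$ is $\{0,1\}$.
In this case the kernel of $\pi_{\nu\mu}$ is called the {\em direction} at $\nu$ towards $\mu$.
\end{definition}

The relation is symmetric, since $(\mu+1)-\nu$ has the same set of values. A direction is a graded submodule of $\gr_\nu M$, different from $0$ and from $\gr_\nu M$.

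\begin{example}\label{direction_example}
Let $\nu$ be basic, and let $I$ be a nonempty proper subset of $\{1,\dots,n\}$. Subtracting $1$ from $d_i$ for all $i\in I$ gives a neighbor $\mu$ of $\nu$.
The map $\pi_{\nu\mu}$ kills $\bar b_i$ for $i\in I$, and sends the other $\bar b_i$ to distinct members of a basis. So the direction towards $\mu$ is
$\bigoplus_{i\in I}\bar b_iA$.
\end{example}

\subsection{Straight paths}

A {\em path} of length $L$ is a sequence of $L+1$ vertices in which consecutive terms are neighbors. It has {\em normalized} representatives $\nu_0,\dots,\nu_L$, meaning that each
$\nu_t-\nu_{t-1}$ has set of values $\{0,1\}$. These are unique up to a common constant.

\begin{definition}
A path is {\em straight} if, for normalized representatives, the sequence $t\mapsto\nu_t(m)$ is convex for every nonzero $m\in M$.
\end{definition}

\begin{lemma}\label{local_lemma}
A path is straight if and only if at each interior vertex, the directions towards the previous and the next vertex have zero intersection.
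\end{lemma}
\begin{proof}
Convexity fails for $m$ at time $t$ exactly when the increment before $t$ is $1$ and the increment after $t$ is $0$. This says that
$\nu_{t-1}(m)<\nu_t(m)$ and $\nu_{t+1}(m)-1<\nu_t(m)$, or in other words that $\bar m\in\gr_{\nu_t}M$ lies in both directions.
Two graded submodules with nonzero intersection share a nonzero homogeneous element, so the lemma follows.
\end{proof}

In particular, subpaths and reversals of straight paths are straight.

\begin{lemma}\label{unique_lemma}
Any two vertices are joined by exactly one straight path.
\end{lemma}
\begin{proof}
Choose representatives $\mu,\nu$ with $\min(\nu-\mu)=0$, and let $L=\max(\nu-\mu)$. For $0\le t\le L$ define the gauge
$$\nu_t=\max(\mu,\ \nu-L+t).$$
Then $\nu_0=\mu$ and $\nu_L=\nu$. If $\nu(m)-\mu(m)=j$, the increments of $\nu_t(m)$ are $L-j$ zeros followed by $j$ ones. Both $j=0$ and $j=L$ occur, so
these gauges are normalized representatives of a straight path.

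Conversely, let $\nu_0,\dots,\nu_L$ be normalized representatives of any straight path with $L\ge 1$. Some vector has last increment $0$, and by convexity all its increments are $0$.
Some vector has first increment $1$, and all its increments are $1$. Hence $\min(\nu_L-\nu_0)=0$ and $\max(\nu_L-\nu_0)=L$. Thus the two end vertices determine $L$, and determine
$\nu_L$ once $\nu_0$ is chosen. A nondecreasing sequence of $L$ zeros and ones is determined by its sum, so every $\nu_t(m)$ is determined too.
\end{proof}

We write $[\xi,\eta]$ for the straight path from the vertex $\xi$ to the vertex $\eta$. By uniqueness it has no repeated vertex.

\subsection{Gates}

\begin{definition}
Let $\omega$ be an interior vertex of a straight path, and let $P,Q$ be the directions at $\omega$ towards the previous and the next vertex. We call $\omega$ a
{\em gate} of the path if every direction $T$ at $\omega$ satisfies $T\cap P=0$ or $T\cap Q=0$.
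\end{definition}

Whether $\omega$ is a gate depends only on $\omega$ and its two neighbors on the path, and not on the orientation of the path.

Given three vertices $\xi,\eta,\zeta$, the {\em leg} at $\xi$ is the longest common initial segment $[\xi,\xi']$ of $[\xi,\eta]$ and $[\xi,\zeta]$.
The legs $[\eta,\eta']$ and $[\zeta,\zeta']$ are defined in the same way.

\begin{proposition}[tripod property]\label{tripod_proposition}
The path $[\xi,\eta]$ is the concatenation of $[\xi,\xi']$, $[\xi',\eta']$ and $[\eta',\eta]$, and the middle piece $[\xi',\eta']$ has no gates.
\end{proposition}
\begin{proof}
Suppose $\eta'$ came strictly before $\xi'$ on $[\xi,\eta]$. Then $[\xi,\zeta]$ would visit $\eta'$ and then $\xi'$, so $[\eta',\zeta]$ would be longer than $[\xi',\zeta]$.
But $[\eta,\zeta]$ would visit $\xi'$ and then $\eta'$, which gives the opposite inequality. This proves the first claim.

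Let $\omega$ be a gate of $[\xi,\eta]$, with directions $P$ towards $\xi$ and $Q$ towards $\eta$. We must show that $\omega$ lies on one of the two legs. This is clear if $\omega=\zeta$.
Otherwise let $T$ be the direction of the first step of $[\omega,\zeta]$. If $T\cap P=0$, then $[\xi,\omega]$ followed by $[\omega,\zeta]$ is straight by Lemma~\ref{local_lemma}.
By Lemma~\ref{unique_lemma} it is $[\xi,\zeta]$, and so $\omega$ lies on the leg at $\xi$. In the same way, if $T\cap Q=0$ then $\omega$ lies on the leg at $\eta$.
\end{proof}

So the gates of $[\xi,\eta]$ are the gates of the two legs, together with at most two others, namely $\xi'$ and $\eta'$.

\subsection{Zigzags}\label{zigzag_subsection}

It remains to find straight paths with many gates. From now on in this section, suppose that $R$ has an independent pair $x,y$.

\begin{notation}\label{uv_notation}
Choose $\ell$ with $2^\ell\ge n-1$, and distinct words $p_2,\dots,p_n$ of length $\ell$ in $x$ and $y$, with $p_2=x^\ell$ and $p_3=y^\ell$. Let $\delta\ge 1$ be their common degree.
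For $r\in R$ put
$$u(r)=\prod_{i=2}^n e_{i1}(p_ir), \qquad v(r)=\prod_{i=2}^n e_{1i}(rp_i).$$
Thus $u(r)$ sends $e_1$ to $e_1+\sum e_ip_ir$ and fixes the other $e_i$, while $v(r)$ fixes $e_1$ and sends $e_i$ to $e_i+e_1rp_i$ for $i\ge2$.
Both $u$ and $v$ are homomorphisms from the additive group of $R$ to $\E_n(R)$.

For $s\in\Z$ let $\nu^s$ be the basic gauge given by the standard basis and the integers $(s,0,\dots,0)$. Let $o$ be the vertex $\nu^0$.
\end{notation}

Let $\deg r\ge 0$ and put $s=\delta+\deg r$. The matrices $u(\pm r)$ do not increase the value of $\nu^s$ on any $e_j$, and hence do not increase it on any vector.
So $u(r)\nu^s=\nu^s$. Likewise $v(r)\nu^{-s}=\nu^{-s}$. We therefore have a path from $o$ to $u(r)o$ and a path from $o$ to $v(r)o$:
\begin{align*}
&\nu^0,\ \nu^1,\ \dots,\ \nu^s=u(r)\nu^s,\ u(r)\nu^{s-1},\ \dots,\ u(r)\nu^0,\\
&\nu^0,\ \nu^{-1},\ \dots,\ \nu^{-s}=v(r)\nu^{-s},\ v(r)\nu^{-s+1},\ \dots,\ v(r)\nu^0.
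\end{align*}
Each has length $2(\delta+\deg r)$. We call the midpoint of the first a {\em peak} and the midpoint of the second a {\em trough}.

A product $g=f_1f_2\cdots f_k$ is {\em alternating} if its factors are alternately of the form $u(r)$ and $v(r)$, starting with either kind, and every argument $r$ has $\deg r\ge0$.
Translate the path belonging to $f_j$ by $f_1\cdots f_{j-1}$, and concatenate. The result is a path from $o$ to $go$, which we call the {\em zigzag} of the product.

\begin{proposition}\label{zigzag_proposition}
The zigzag of an alternating product is straight, and its gates are exactly its peaks.
\end{proposition}
\begin{proof}
Up to translation and reversal, there are three kinds of interior vertex. In each case the two directions $P,Q$ are given by Example~\ref{direction_example}, applied to the standard basis or to its image under
$u(r)$ or $v(r)$. We check that $P\cap Q=0$, so that Lemma~\ref{local_lemma} applies, and we decide whether the vertex is a gate. Since $n\ge3$, the submodule
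$T_0=\bar e_1A\oplus\bar e_2A$ is a direction at every $\nu^s$.

\smallskip
{\em Case 1: the vertex $\nu^t$, between $\nu^{t-1}$ and $\nu^{t+1}$.} This includes the junctions between consecutive factors, because the product is alternating. The directions are
$\bar e_1A$ and $\bigoplus_{i\ge2}\bar e_iA$. Their intersection is zero. Both meet $T_0$, so the vertex is not a gate.

\smallskip
{\em Case 2: a trough.} Here
$$P=\bigoplus_{i\ge2}\bar e_iA, \qquad Q=\bigoplus_{i\ge2}(\bar e_i+\bar e_1\bar r\bar p_i)A.$$
An element $\sum(\bar e_i+\bar e_1\bar r\bar p_i)a_i$ of $Q$ lies in $P$ only if $\bar r\sum\bar p_ia_i=0$. By Lemma~\ref{monomial_lemma} every $a_i$ is then zero.
So $P\cap Q=0$. Both $P$ and $Q$ meet $T_0$, so the vertex is not a gate.

\smallskip
{\em Case 3: a peak.} Here
$$P=\bar e_1A, \qquad Q=qA, \quad\text{where } q=\bar e_1+\sum_{i\ge2}\bar e_i\bar p_i\bar r.$$
Since $A$ is a domain, $P\cap Q=0$. Let $T$ be any direction at the peak. By Lemma~\ref{embedding_lemma}, $T$ is the kernel of a nonzero $A$-linear map $\pi$ to a free $A$-module.
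Suppose $T$ has nonzero intersection with both $P$ and $Q$. A free module over a domain is torsion free, so $\pi(\bar e_1)=0$ and $\pi(q)=0$. Subtracting, and cancelling $\bar r$, gives
$$\sum_{i\ge2}\pi(\bar e_i)\,\bar p_i=0.$$
Apply Lemma~\ref{monomial_lemma} to each coordinate of this equation. We get $\pi(\bar e_i)=0$ for all $i$, so $\pi=0$. This contradiction shows that the peak is a gate.
\end{proof}

\begin{remark}
Cases 2 and 3 use the two halves of the definition of an independent pair. Over a commutative ring, the relation $p_2p_3-p_3p_2=0$ spoils both.
\end{remark}

\section{Quasimorphisms}\label{quasimorphism_section}

We keep the hypotheses and notation of \S~\ref{zigzag_subsection}.

\subsection{Gap words}

\begin{definition}
Suppose the gates of $[\xi,\eta]$ occur at times $t_1<\dots<t_k$. The {\em gap word} $\gap(\xi,\eta)$ is the sequence $(t_2-t_1,\dots,t_k-t_{k-1})$, regarded as a word whose letters are positive integers.
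It is empty if $k\le1$. For $g\in\GL_n(R)$ we abbreviate $\gap(o,go)$ to $\gap(g)$.
\end{definition}

Write $X^\dagger$ for the reversal of a word $X$, so that $\gap(\eta,\xi)=\gap(\xi,\eta)^\dagger$. Given three vertices, let $X_\xi=\gap(\xi,\xi')$ be the gap word of the leg at $\xi$, and
define $X_\eta$ and $X_\zeta$ similarly. Proposition~\ref{tripod_proposition} gives
\begin{equation}\label{gap_equation}
\gap(\xi,\eta)=X_\xi\,Z\,X_\eta^\dagger \quad\text{for some word $Z$ of length at most $3$,}
\end{equation}
and likewise for the other two sides.

Fix a word $\sigma$ of length at least $2$. Let $c_\sigma(X)$ be the largest number of disjoint copies of $\sigma$ in $X$, and put $f_\sigma(X)=c_\sigma(X)-c_\sigma(X^\dagger)$.

\begin{lemma}\label{counting_lemma}
The function $g\mapsto f_\sigma(\gap(g))$ is a quasimorphism on $\GL_n(R)$ with defect at most $6$. Its homogenization $\phi_\sigma$ has defect at most $12$.
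\end{lemma}
\begin{proof}
We claim that for words $X,Z,Y$ with $Z$ of length at most $3$,
$$0\le c_\sigma(XZY)-c_\sigma(X)-c_\sigma(Y)\le2.$$
The lower bound is clear. For the upper bound, consider disjoint copies of $\sigma$ contained neither in $X$ nor in $Y$. If $Z$ is empty there is at most one. Otherwise each uses a letter of $Z$.
If there were three, the middle one would lie inside $Z$, and $Z$ would have length at least $4$. This proves the claim.

Applying the claim to $XZY$ and to its reversal gives $|f_\sigma(XZY)-f_\sigma(X)-f_\sigma(Y)|\le2$. By (\ref{gap_equation}), the number $f_\sigma(\gap(\xi,\eta))$ is therefore within $2$ of
$f_\sigma(X_\xi)-f_\sigma(X_\eta)$. Adding over the three sides,
$$|f_\sigma(\gap(\xi,\eta))+f_\sigma(\gap(\eta,\zeta))+f_\sigma(\gap(\zeta,\xi))|\le6.$$
Now take $(\xi,\eta,\zeta)=(o,go,gho)$. The three gap words are $\gap(g)$, $\gap(h)$ and $\gap(gh)^\dagger$.
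\end{proof}

\subsection{Lower bounds}

\begin{theorem}[Positivity theorem]\label{positivity_theorem}
Let $R$ have an independent pair, and let $n\ge 3$. There is a free subgroup $H$ of rank $2$ in $\E_n(R)$
such that for every nontrivial $h\in H$, some homogeneous quasimorphism $\phi$ on $\GL_n(R)$
has $\phi(h)\ge 1$ and defect at most $12$. In particular $\scl(h)\ge 1/24$ in $\E_n(R)$.
The space of homogeneous quasimorphisms on $\E_n(R)$ is infinite dimensional.
\end{theorem}
\begin{proof}
Put $a_1=xx$, $a_{-1}=xy$, $a_2=yx$ and $a_{-2}=yy$. By Lemma~\ref{monomial_lemma}, the difference of any two of these has degree $2\deg x$. For $j=1,2$ define
$$g_j=v(a_j)\,u(1)\,v(x^{2j+1})\,u(1)\,v(x^{2j+2})\,u(1)\,v(-a_{-j}), \qquad g_{-j}=g_j^{-1}.$$
For each of the four indices $j$, this expresses $g_j$ as an alternating product that begins with $v(a_j)$ and ends with $v(-a_{-j})$.

Let $h=g_{j_1}\cdots g_{j_m}$ be a nonempty reduced word. Where $g_j$ is followed by $g_k$ we have $k\ne-j$, and the two adjacent factors combine to $v(a_k-a_{-j})$. So $h$ is an alternating product,
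and Proposition~\ref{zigzag_proposition} computes its gap word. Two consecutive peaks separated by a factor $v(r)$ are $4\delta+2\deg r$ steps apart. Hence
$$\gap(h)=B_{j_1}\,\epsilon\,B_{j_2}\,\epsilon\cdots\epsilon\,B_{j_m}$$
where $\epsilon$ is a single letter, each $B_j$ is a word of length two, and $B_{-j}=B_j^\dagger$. The letter $\epsilon$ and the four letters of $B_1$ and $B_2$ are distinct, since they come
from arguments of degree $2,3,4,5,6$ times $\deg x$.

In particular $\gap(h)$ is nonempty, so $h\ne1$, and $H=\langle g_1,g_2\rangle$ is free of rank $2$. Moreover $\gap(h)^\dagger=\gap(h^{-1})$. For reduced words $h$ and $h'$, the copies of $\gap(h)$
in $\gap(h')$ correspond exactly to the copies of $h$ in $h'$, and disjoint copies correspond to disjoint copies.

Let $h\in H$ be nontrivial. Homogeneous quasimorphisms are class functions, so we may assume that $h$ is cyclically reduced. Take $\sigma=\gap(h)$. For $k\ge1$ the word $h^k$ contains $k$ disjoint copies of $h$.
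The word $h^{-k}$ contains none, since otherwise $h$ would be a cyclic permutation of $h^{-1}$, and no nontrivial element of a free group is conjugate to its inverse. So $\phi_\sigma(h)\ge1$.
Lemma~\ref{counting_lemma} bounds the defect, and (\ref{Bavard_inequality}) gives $\scl(h)\ge1/24$.

Finally, for $k\ge 1$ let $h_k=g_1g_2^kg_1$ and $\sigma_k=\gap(h_k)$. Then $\phi_{\sigma_k}(h_l)$ is nonzero if and only if $k=l$. So the restrictions of the $\phi_{\sigma_k}$ to $\E_n(R)$ are linearly independent.
\end{proof}

\begin{corollary}[Stable $w$-length inequality]\label{sl_corollary}
Let $R$ have an independent pair, and let $n\ge3$. For every nontrivial $w\in[F,F]$ there is a $w$-word $g$ in $\E_n(R)$ with
$$\frac 1 {24\,\scl(w)+12} \le \sl(g|w) \le 1.$$
\end{corollary}
\begin{proof}
We may assume $F$ has finite rank. Embed $F$ in $H$, and let $g$ be the image of $w$. The lower bound follows from Theorem~\ref{positivity_theorem} and (\ref{CZ_inequality}).
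The upper bound holds for every $w$-word.
\end{proof}

\begin{corollary}
With the same hypotheses, let $h\in H$ be nontrivial and let $k\ge1$. If $h^k$ is a product of $m$ conjugates of elementary matrices in $\GL_n(R)$, then $m\ge k/12$.
\end{corollary}
\begin{proof}
An elementary matrix is conjugate to its inverse by a diagonal matrix of signs, so every homogeneous quasimorphism on $\GL_n(R)$ vanishes on its conjugacy class. With $\phi$ as in
Theorem~\ref{positivity_theorem}, we get $k\le\phi(h^k)\le12m$.
\end{proof}

\section{Acylindrical hyperbolicity}\label{acylindrical_section}

Let a group $G$ act by isometries on a hyperbolic graph with base vertex $o$. An element $g$ is {\em loxodromic} if $d(o,g^ko)$ grows linearly in $k$. It satisfies {\em WPD}
\cite{Bestvina_Fujiwara} if for every $\varepsilon$ there is a $k$ such that only finitely many elements of $G$ move both $g^{-k}o$ and $g^ko$ by at most $\varepsilon$.
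We use two results of Osin \cite{Osin}, Theorem~1.2 and Corollary~1.5.
\begin{enumerate}
\item[(O1)] A group which is not virtually cyclic, and which acts on a hyperbolic graph with a loxodromic element satisfying WPD, is acylindrically hyperbolic.
\item[(O2)] If $G$ is acylindrically hyperbolic, and $S$ is a subgroup with $S\cap gSg^{-1}$ infinite for all $g\in G$, then $S$ is acylindrically hyperbolic.
\end{enumerate}
Abelian groups and finite groups are not acylindrically hyperbolic.

\subsection{A hyperbolic graph}

We keep the hypotheses and notation of \S~\ref{zigzag_subsection}. Let $\gamma(\xi,\eta)$ be the number of gates of $[\xi,\eta]$. Let $C$ be the graph on the set of all vertices in which distinct
$\xi$ and $\eta$ are joined by an edge when $\gamma(\xi,\eta)=0$. This is an analogue of the additional length graph of \cite{CW_graph}. Neighbors are joined by an edge, so every straight path is a path in $C$,
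and $C$ is connected. Let $d$ be its path metric.

The group $\GL_n(R)$ acts on $C$ by isometries. A central unit $\lambda$ satisfies $\nu(\lambda m)=\nu(m\lambda)=\nu(m)+\deg\lambda$, so it fixes every vertex. Thus $\PE_n(R)$ acts on $C$.

\begin{lemma}\label{hyperbolic_lemma}
The graph $C$ is hyperbolic, and $\gamma(\xi,\eta)\le2d(\xi,\eta)$ for all $\xi,\eta$. The element $g=u(1)v(1)$ is loxodromic.
\end{lemma}
\begin{proof}
We use the criterion of Bowditch \cite{Bowditch}, Proposition~3.1. Suppose each pair of vertices in a connected graph is assigned a connected subgraph containing it. Suppose the subgraphs assigned to pairs at distance at most $1$ have
uniformly bounded diameter, and that for any three vertices, each of the three subgraphs lies in a uniformly bounded neighborhood of the union of the other two. Then the graph is hyperbolic.

Assign the path $[\xi,\eta]$ to the pair $\xi,\eta$. A straight path without gates has vertex set of diameter at most $1$ in $C$, because its subpaths have no gates. This gives the first condition,
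and together with Proposition~\ref{tripod_proposition} it gives the second.

The same proposition gives $\gamma(\xi,\eta)\le\gamma(\xi,\zeta)+\gamma(\zeta,\eta)+2$, and so $\gamma\le2d$ by induction on $d$. By Proposition~\ref{zigzag_proposition} we have
$\gamma(o,g^ko)=k$ for $k\ge1$. Hence $d(o,g^ko)\ge k/2$.
\end{proof}

\begin{lemma}\label{stability_lemma}
Suppose $\gamma(\xi,\xi_1)\le c$ and $\gamma(\eta,\eta_1)\le c$. Let $\tau$ be a subpath of $[\xi,\eta]$ with at least $c+3$ gates of $[\xi,\eta]$ on each side of it. Then $\tau$ is a subpath of $[\xi_1,\eta_1]$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{tripod_proposition} to $\xi,\eta,\xi_1$. The leg at $\xi$ is part of $[\xi,\xi_1]$, so it has at most $c$ gates. Therefore every gate of $[\xi,\eta]$ after the first $c+2$ lies on the leg at $\eta$.
So $[\xi_1,\eta]$ contains $\tau$ and the whole of $[\xi,\eta]$ after $\tau$. In particular, $[\xi_1,\eta]$ has at least $c+3$ gates after $\tau$. Now repeat the argument from the other end, with the vertices $\eta,\xi_1,\eta_1$.
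\end{proof}

Write $u=u(1)$, and let $\tau$ be the path
$$\nu^{-1},\ \nu^0,\ \nu^1,\ \dots,\ \nu^\delta=u\nu^\delta,\ \dots,\ u\nu^1,\ u\nu^0,\ u\nu^{-1}.$$
By Proposition~\ref{zigzag_proposition}, for each $k\ge1$ it is a subpath of $[g^{-k}o,g^ko]$, with $k$ gates before it and $k-1$ gates after it.

\begin{lemma}\label{stabilizer_lemma}
Suppose every nonzero element of $R$ has degree at least $0$, and that the degree zero part of $A$ is central in $A$. If $h\in\GL_n(R)$ fixes every vertex of $\tau$, then
$h$ is a scalar matrix whose entry $\lambda$ has degree $0$ and commutes with $p_2,\dots,p_n$.
\end{lemma}
\begin{proof}
Let $R_0$ be the subring of elements of degree at most $0$; it is identified with the degree zero part of $A$. Every gauge has a minimum on $M\setminus\{0\}$, and the action of $\GL_n(R)$ preserves this minimum.
So a matrix that fixes a vertex fixes each gauge representing it.

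Now $\{\nu^{-1}\le-1\}=e_1R_0$ and $\{\nu^1\le0\}=\bigoplus_{i\ge2}e_iR_0$. The matrix $h$ preserves both sets, so $h=\diag(\lambda,B)$ is block diagonal, with blocks of sizes $1$ and $n-1$
and entries in $R_0$. The matrix $u^{-1}hu$ also fixes $\nu^{-1}$ and $\nu^1$, so it too is block diagonal. Its lower left block is $Bp-p\lambda$, where $p$ is the column with entries $p_2,\dots,p_n$.
Therefore $Bp=p\lambda$.

Taking terms of degree $\delta$ gives $B\bar p=\bar p\lambda=\lambda\bar p$ over $A$. By Lemma~\ref{monomial_lemma}, $B$ is the scalar matrix $\lambda$. The equation $Bp=p\lambda$ now says that $\lambda$ commutes with each $p_i$.
\end{proof}

\begin{proposition}\label{WPD_proposition}
Let $R$ have an independent pair and satisfy the hypotheses of Lemma~\ref{stabilizer_lemma}. Suppose that every element of degree $0$ commuting with $p_2,\dots,p_n$ is central in $R$.
Then $g$ satisfies WPD in $\PE_n(R)$, and $\PE_n(R)$ is acylindrically hyperbolic. If $\E_n(R)$ has finite center, then it too is acylindrically hyperbolic.
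\end{proposition}
\begin{proof}
Given an integer $\varepsilon\ge 0$, put $c=2\varepsilon$ and $k=c+4$. Suppose $h\in\E_n(R)$ moves both $g^{-k}o$ and $g^ko$ by at most $\varepsilon$. The path $h\tau$ lies in $[hg^{-k}o,hg^ko]$, with at least $c+3$ gates on each side.
By Lemmas~\ref{hyperbolic_lemma} and~\ref{stability_lemma}, $h\tau$ is a subpath of the finite path $[g^{-k}o,g^ko]$. So there are only finitely many possibilities for the restriction of $h$ to the vertices of $\tau$.
By Lemma~\ref{stabilizer_lemma}, this restriction determines $h$ modulo the center. This proves WPD in $\PE_n(R)$, and also in $\E_n(R)$ if the center is finite.

The free group $H$ of Theorem~\ref{positivity_theorem} meets the center trivially, so neither group is virtually cyclic. Now apply Lemma~\ref{hyperbolic_lemma} and (O1).
\end{proof}

\subsection{Graded rings}

\begin{theorem}[Dichotomy theorem]\label{dichotomy_theorem}
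Let $R=\bigoplus_{d\ge 0}R_d$ be a graded domain in which $R_0$ is central, and let $n\ge 3$. Then
$\PE_n(R)$ is acylindrically hyperbolic if and only if $R$ is neither left nor right Ore.
\end{theorem}
\begin{proof}
Suppose $R$ is neither left nor right Ore. Then $R$ is not commutative, so $R\ne R_0$. By Lemma~\ref{Ore_lemma} there is an independent pair, and Proposition~\ref{WPD_proposition} applies.

For the converse, inverse transposition identifies $\E_n(R)$ with $\E_n$ of the opposite ring, so we may suppose that $R$ is left Ore. We may also suppose that $R$ is infinite, since otherwise $\E_n(R)$ is finite.
Let $S$ be the stabilizer of the vector $e_1$ in $\E_n(R)$. It meets the center trivially, so it embeds in $\PE_n(R)$. The matrices $1+e_1\rho$, where $\rho$ is a row vector with $\rho e_1=0$, form an infinite abelian normal subgroup
$N$ of $S$.

Let $h\in\E_n(R)$. Since $R$ is left Ore, there are $a,b\in R$, not both zero, with $ah_{21}+bh_{31}=0$. The row $\rho=(0,a,b,0,\dots,0)$ kills both $e_1$ and $he_1$. So the
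infinitely many matrices $1+e_1r\rho$, for $r\in R$, lie in $S\cap hSh^{-1}$. If $\PE_n(R)$ were acylindrically hyperbolic, two applications of (O2) would show that $S$, and then $N$, are acylindrically hyperbolic. But $N$ is abelian.
\end{proof}

\begin{corollary}\label{universal_corollary}
Let $R$ be a free associative algebra on at least two letters, over $\Z$ or over a finite field, and let $n\ge 3$. Then $\E_n(R)$ is
acylindrically hyperbolic. In particular, every countable group embeds in a quotient of $\E_n(R)$, and $\E_n(R)$ has a
nonabelian free normal subgroup, which contains no nontrivial elementary matrix.
\end{corollary}
\begin{proof}
The ring $R$ has finitely many units, so the center of $\E_n(R)$ is finite and Proposition~\ref{WPD_proposition} applies. Dahmani, Guirardel and Osin proved that every countable group embeds in a quotient of any given
acylindrically hyperbolic group, and that such a group has a nonabelian free normal subgroup (\cite{DGO}, Chapter~8; see also \cite{Osin}).

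Suppose a normal subgroup of $\E_n(R)$ contains some $e_{ij}(r)$ with $r\ne0$. Conjugating by signed permutation matrices shows that it contains $e_{12}(r)$ and $e_{13}(r)$. These generate an abelian group which is not cyclic, so
the normal subgroup is not free.
\end{proof}

\begin{remark}
Two further consequences for these groups follow from general theory. Every nontrivial word whose exponent sums do not have greatest common divisor $1$ has unbounded length \cite{BBF}. This includes words such as $x^2$, whose stable length is zero.
Also, the second bounded cohomology with coefficients in the regular representation is infinite dimensional \cite{Hull_Osin}.
\end{remark}

\subsection{A simple ring}

\begin{theorem}\label{simple_theorem}
There is a simple domain $R$ such that $\PE_n(R)$ is acylindrically hyperbolic, and hence not simple, for every $n\ge 3$.
\end{theorem}
\begin{proof}
Let $K$ be the field of rational functions over $\Q$ in variables $t_\alpha$, one for each word $\alpha$ in the letters $x$ and $y$. Let these letters act on $K$ as the derivations with $x(t_\alpha)=t_{x\alpha}$ and
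$y(t_\alpha)=t_{y\alpha}$. Let $R$ be the ring of operators on $K$ generated by $x$, $y$ and the multiplications by elements of $K$.

For $a\in K$ we have $xa-ax=x(a)$ and $ya-ay=y(a)$. So every element of $R$ is a finite sum $\sum a_\alpha\alpha$ with $a_\alpha\in K$. This expression is unique. Indeed, if $\beta$ is longer than every index that occurs in the
$a_\alpha$, the operator sends $t_\beta$ to $\sum a_\alpha t_{\alpha\beta}$, which is zero only if every $a_\alpha$ is zero. Word length therefore filters $R$, and the associated graded ring is the free algebra
$K\langle x,y\rangle$, with $K$ central. So $R$ is a domain with a degree function, $x,y$ is an independent pair, and the hypotheses of Lemma~\ref{stabilizer_lemma} hold.

To see that $R$ is simple, let $z$ be a nonzero element of least degree in a nonzero ideal. For $a\in K$ the element $za-az$ has smaller degree, so it is zero. Thus $z$ is a $K$-linear operator on $K$. It is
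multiplication by a nonzero element, and hence a unit.

Finally, suppose $\lambda\in K$ commutes with $p_2=x^\ell$ and $p_3=y^\ell$. The coefficient of $x^{\ell-1}$ in $x^\ell\lambda-\lambda x^\ell$ is $\ell\,x(\lambda)$, so $x(\lambda)=0$. Similarly $y(\lambda)=0$, and so $\lambda$ is central.
Proposition~\ref{WPD_proposition} shows that $\PE_n(R)$ is acylindrically hyperbolic. By \cite{DGO} it has a nonabelian free normal subgroup, so it is not simple.
\end{proof}

The Dichotomy theorem shows that commutative universal lattices are not acylindrically hyperbolic. It does not rule out quasimorphisms of some other origin.

\begin{question}
Does stable $w$-length vanish on $\SL(n,\Z[x_1,\dots,x_k])$ for all $w$, all $k$ and all $n\ge3$?
\end{question}

\end{document}
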